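# The Schur–Horn theorem for normal operators and commuting tuples in II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact diagonals of the closed unitary orbit of a normal operator, for every masa in a II₁ factor with separable predual. Beyond majorization there is one obstruction, an integrality condition. We also show that majorization alone describes the diagonals of a commuting tuple precisely when its spectral distribution is purely atomic or is carried by a line. The main tool is a lifting theorem valid for every subalgebra of uniform infinite index. It proves the multivariable carpenter conjecture of Massey and Ravichandran, and it extends the self-adjoint Schur–Horn theorem from masas to all such subalgebras.

## 1. Introduction

Let $M$ be a II₁ factor with trace $\tau$, and let $E_N$ be the trace-preserving conditional expectation onto a von Neumann subalgebra $N$. A *tuple* is a finite $n$-tuple of self-adjoint operators. A normal operator is regarded as a commuting pair.

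The *law* of a commuting tuple $s$ is the measure $U\mapsto\tau(1_U(s))$ on $\mathbb R^n$. Write $\mathcal U(s)$ for the unitary orbit of $s$ and $\mathcal O(s)$ for its norm closure. The latter consists of all commuting tuples with the same law as $s$.

Let $a,s$ be commuting tuples with laws $\mu,\nu$. We write $a\prec s$, or $\mu\prec\nu$, if $\int\varphi\,d\mu\le\int\varphi\,d\nu$ for every convex $\varphi$. By Strassen's theorem [St], this holds if and only if there is a *martingale kernel* from $\mu$ to $\nu$. This is a Borel family of probability measures $\gamma_p$, with barycentre $p$, such that $\int\gamma_p\,d\mu(p)=\nu$.

If $a=E_N(t)$ with $t\in\mathcal O(s)$, then such a kernel is defined by
$$\tau\big(1_S(a)1_U(t)\big)=\int_S\gamma_p(U)\,d\mu(p).\tag{1}$$
Indeed, the left side is the joint spectral measure, at $1\in L^2(M)$, of left multiplication by $a$ and right multiplication by $t$, and $\tau(1_S(a)t)=\tau(1_S(a)a)$. So majorization is necessary. The Schur–Horn problem asks for an exact description of $E_A(\mathcal O(s))$ when $A$ is a masa.

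### Previous results

For one self-adjoint operator, the problem was posed by Arveson and Kadison [AK]. It extends Kadison's carpenter problem for projections [Ka]. Bhat and Ravichandran [BR] solved it for finite spectra and obtained an approximate solution in general. Dykema, Fang, Hadwin and Smith [DFHS] solved it for particular masas. Ravichandran [Ra] then showed that majorization suffices for every masa. Recently, Bisch and Cáceres [BC] proved the carpenter theorem, for one projection, for subfactors of uniform infinite index. This made exact an approximate result of Popa [Po3].

For commuting tuples, Massey and Ravichandran [MR] proved that majorization suffices when **both** tuples have finite spectrum. They also showed that it always describes the norm closure of the set of diagonals. Kennedy and Skoufranis [KS] independently obtained approximate results for normal operators. An example in [MR] shows that majorization does not always suffice for an exact solution. That paper leaves the nature of the obstruction open and conjectures a multivariable carpenter theorem.

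### New results

A subalgebra $N\subset M$ has *uniform infinite index* if $M\not\prec_M N$ in the sense of Popa's intertwining theory. Equivalently [Po2], there is a net of unitaries $u_\iota\in M$ such that
$$\|E_N(yu_\iota y')\|_2\to0\qquad(y,y'\in M).\tag{2}$$
Examples include all masas and all irreducible subfactors of infinite index.

The *flat* of a martingale kernel $\gamma$ at $p$ is the affine hull of $\operatorname{supp}\gamma_p$. Call $\gamma$ *tame* if, off a $\mu$-null set, it has only countably many flats of positive dimension. Call it *strictly tame* if, off a null set, it has only countably many flats altogether.

**Theorem A.** *Let $N\subset M$ have uniform infinite index. Let $a$ in $N$ and $s$ in $M$ be commuting tuples with laws $\mu,\nu$. If there is a tame martingale kernel from $\mu$ to $\nu$, then $a\in E_N(\mathcal O(s))$. If there is a strictly tame one, then $a\in E_N(\mathcal U(s))$.*

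**Corollary 1.1.** *Let $N\subset M$ have uniform infinite index, and let $a$ in $N$ and $s$ in $M$ be commuting tuples.*

1. *If $0\le a_k\le1$ for all $k$, there are commuting projections $q_k\in M$ with $E_N(q_k)=a_k$. If also $\sum a_k=1$, they can be chosen with $\sum q_k=1$.*
2. *If $a\prec s$ and either law is purely atomic, then $a\in E_N(\mathcal U(s))$.*
3. *If $a\prec s$ and the law of $s$ is carried by a line, in particular if $n=1$, then $a\in E_N(\mathcal O(s))$.*
4. *If $a\prec s$ and $0<\varepsilon<1$, then $(1-\varepsilon)a+\varepsilon\tau(s)\in E_N(\mathcal U(s))$.*

For masas, (1) is the conjecture of [MR], while (2) and (4) strengthen its exact and approximate theorems. Part (3) contains the II₁ Schur–Horn theorem for a prescribed masa from [Ra] and the carpenter theorem of [BC]. We use none of these results.

To state the theorem on normal operators, we need the irreducible convex paving of De March and Touzi [DT, Theorem 2.1]. For compactly supported $\mu\prec\nu$, they construct a martingale kernel $\hat\gamma$ whose *cells* $K(p)=\operatorname{conv}\operatorname{supp}\hat\gamma_p$ have two properties.

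* **(P1)** Every martingale kernel $\gamma$ from $\mu$ to $\nu$ satisfies $\gamma_p(K(p))=1$ for $\mu$-a.e. $p$.
* **(P2)** Distinct cells have disjoint relative interiors.

The map $K$ is determined a.e. by $\mu$ and $\nu$. We regard it as a Borel map from a conull set $X$ to the compact convex sets with the Hausdorff metric.

Call a cell $I$ *thin* if it is a nondegenerate segment and $\mu\{K=I\}=0$. Let $X_*$ be the set of points whose cell is thin, and put $z=1_{X_*}(a)$. Let $Z$ be the unital von Neumann algebra generated by the projections
$$1_{X_*\cap K^{-1}(\mathcal S)}(a),\qquad \mathcal S\text{ a Borel set of segments}.$$

**Theorem B.** *Let $A$ be a masa in a II₁ factor $M$ with separable predual. Let $a\in A$ and $s\in M$ be normal, with laws $\mu\prec\nu$. Take the central decomposition*
$$(Z'\cap M,\tau)=\int_\Omega^\oplus (P_\omega,\tau_\omega)\,d\omega,$$
*and let $\mu_\omega$ be the law of $a_\omega$. Then $a\in E_A(\mathcal O(s))$ if and only if there is a measurable family of probability measures $\nu_\omega$ such that:*

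1. *$\int\nu_\omega\,d\omega=\nu$, and $\mu_\omega\prec\nu_\omega$ for a.e. $\omega$;*
2. *for a.e. $\omega$ with $P_\omega\cong M_d(\mathbb C)$, the measure $\nu_\omega$ is an average of $d$ point masses, not necessarily distinct.*

Condition (1) alone can always be met, by $\nu_\omega=\int\hat\gamma_p\,d\mu_\omega(p)$. So the only obstruction is the integrality condition (2).

**Corollary 1.2.** *In the setting of Theorem B, the following hold.*

1. *If $Z'\cap M$ has no type I summand, in particular if $\mu(X_*)=0$, then $a\in E_A(\mathcal O(s))$.*
2. *For a generator masa of $L(\mathbb F_2)$, we have $a\in E_A(\mathcal O(s))$ if and only if $\mu(X_*)=0$.*
3. *Suppose $s$ is unitary. For $p\in X_*$ write $p=(1-b(p))\zeta_0+b(p)\zeta_1$, where $\zeta_0,\zeta_1$ are the endpoints of $K(p)$ in lexicographic order. Put $b=0$ elsewhere. Then $a\in E_A(\mathcal O(s))$ if and only if $\operatorname{Tr}b(a_\omega)\in\mathbb Z$ in almost every matrix fibre $P_\omega$.*

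By (1) and (2), a pair of planar laws $\mu\prec\nu$ is realizable for every masa and every choice of $a$ exactly when $\mu(X_*)=0$.

For an example of (3), let $s$ be a Haar unitary and let $a=a^*$ have the law of $\operatorname{Re}s$. The cells are vertical chords, $Z=W^*(a)$ and $b=1/2$. Hence $a$ is the diagonal of a Haar unitary if and only if $\{a\}'\cap M$ has no summand of type $\mathrm I_d$ with $d$ odd.

Our last theorem shows that the hypotheses on $s$ in Corollary 1.1(2) and (3) are optimal.

**Theorem C.** *Let $A$ be any masa in a II₁ factor with separable predual, and let $s$ be a commuting $n$-tuple. Then*
$$E_A(\mathcal O(s))=\{a\in A_{\rm sa}^n:a\prec s\}$$
*if and only if the law of $s$ is purely atomic or is carried by a line.*

We do not prove an analogue of Theorem B for $n\ge3$. Section 6 shows that it would contain the diagonal problem for normal matrices.

## 2. Three lemmas

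The first lemma is a form of Lyapunov's theorem, proved by Lindenstrauss's method [Li].

**Lemma 2.1.** *Let $D\subset fMf$ be a diffuse abelian von Neumann algebra with unit $f$, and let $x$ be a tuple in $M$. Let $(h_i)$ be a countable family in $D_+$ with sum $f$. There are projections $f_i\in D$ with sum $f$ such that $\tau(f_i)=\tau(h_i)$ and $\tau(xf_i)=\tau(xh_i)$.*

*Proof.* Consider the families $(g_i)$ in $D_+$ with $\sum g_i\le f$, $\tau(g_i)=\tau(h_i)$ and $\tau(xg_i)=\tau(xh_i)$. They form a nonempty convex set, compact in the product weak* topology, and each of them has sum $f$. Take an extreme point.

If some $g_i$ is not a projection, there are $j\ne i$, $\delta>0$ and a nonzero projection $q\in D$ with $g_i,g_j\ge\delta q$. Since $Dq$ is infinite-dimensional, it contains a self-adjoint $c\neq0$ with $\|c\|\le\delta$, $\tau(c)=0$ and $\tau(xc)=0$. Replacing $(g_i,g_j)$ by $(g_i\pm c,g_j\mp c)$ contradicts extremality. ∎

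For a fixed tuple $x$, not necessarily commuting, define the *mean* of a nonzero projection $f$ by
$$m(f)=\tau(xf)/\tau(f)\in\mathbb R^n.$$
Part (b) of the next lemma also follows from a stronger theorem of Wen, Fang and Yao [WFY].

**Lemma 2.2.** *(a) Nonzero projections $g_0,\dots,g_d$ have mutually orthogonal nonzero subprojections $g_j'$, of equal trace, with $g_i'xg_j'=0$ for $i\neq j$.*

*(b) Every nonzero projection $f$ has a nonzero subprojection $g$ with $gxg=m(f)g$.*

*Proof.* (a) Choose the $g_j'\le g_j$ successively, of trace $\delta$ and orthogonal to the ranges of $g_i'$ and $x_kg_i'$ for all $i<j$ and all $k$. The join of these ranges has trace at most $d(n+1)\delta$, so this is possible for small $\delta$.

(b) Work in $fMf$, so that $f=1$. We first show that every nonzero projection $q$ has a nonzero subprojection on which $x$ compresses to scalars. Treating the coordinates in turn, it is enough to consider one nonscalar self-adjoint $y\in qMq$.

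Choose $\lambda$ and $\varepsilon>0$ so that both spectral projections $\{\pm(y-\lambda)\ge\varepsilon\}$ in $qMq$ are nonzero. Choose partial isometries $v_\pm$ into these projections with a common initial projection $r\ne0$. The elements $b_\pm=\pm v_\pm^*(y-\lambda)v_\pm$ are positive and invertible in $rMr$. The nonzero element $w=v_+b_+^{-1/2}+v_-b_-^{-1/2}$ satisfies $w^*(y-\lambda)w=r-r=0$. Its range projection is the required subprojection.

It follows that
$$W=\{\lambda\in\mathbb R^n: gxg=\lambda g\text{ for some projection }g\ne0\}$$
is nonempty. It is also convex. Given $\lambda_0,\lambda_1\in W$, apply (a) to corresponding projections, and choose partial isometries $v_0,v_1$ onto $g_0',g_1'$ with a common initial projection. The range projection of $\sqrt{1-\theta}\,v_0+\sqrt\theta\,v_1$ gives the point $(1-\theta)\lambda_0+\theta\lambda_1$.

Suppose $\tau(x)\notin W$. By proper separation in $\mathbb R^n$, there is an affine function $\phi$ with $\phi(\tau(x))=0$ which is nonpositive and not identically zero on $W$. Then $\phi(x)$ is nonzero and has trace zero. Hence $q=1_{[\varepsilon,\infty)}(\phi(x))\neq0$ for some $\varepsilon>0$. A scalar compression under $q$ gives $\lambda\in W$ with $\phi(\lambda)\ge\varepsilon$, a contradiction. ∎

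The third lemma is where uniform infinite index is used.

**Lemma 2.3.** *Let $N\subset M$ have uniform infinite index. Let $e\in N$ and $g\in M$ be projections of equal trace, and let $y_1,\dots,y_k\in M$. There is $w\in M$ with $w^*w=e$, $ww^*=g$ and $E_N(y_i^*w)=0$ for all $i$.*

*Proof.* Let $Y$ be the row $(gy_1,\dots,gy_k)$, and apply $E=E_N$ to matrices entrywise. The set
$$\mathcal K=\{w\in gMe:\|w\|\le1,\ E(Y^*w)=0\}$$
is nonempty, convex and weakly compact in $L^2(M)$. By Baire's theorem, the weakly lower semicontinuous function $\|\cdot\|_2$ on $\mathcal K$ has a point of continuity $w$. Thus every net in $\mathcal K$ converging weakly to $w$ converges to it in $L^2$. We show that $w^*w=e$. Then $ww^*=g$ by equality of traces.

Suppose $w^*w\ne e$. Write $w=v|w|$ with $v^*v=e$ and $vv^*=g$. For some $\delta>0$, the spectral projection $q\le e$ of $|w|$ for $[0,1-\delta]$ is nonzero. Choose finitely many partial isometries $c_i$ with $c_i^*c_i\le q$ and $\sum c_ic_i^*=1$.

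For the net in (2), we have $\sum_{i,j}\|c_i^*u_\iota c_j\|_2^2=1$. So for some $i,j$ and some subnet, the elements $\eta_\iota=\delta v c_i^*u_\iota c_j$ satisfy
$$\inf_\iota\|\eta_\iota\|_2>0,\qquad \|w+\eta_\iota\|\le1,\qquad \|E(y\eta_\iota)\|_2\to0\quad(y\in M).$$
In particular, $\eta_\iota\to0$ weakly. It suffices to prove that the $L^2$-distance from $w+\eta_\iota$ to $\mathcal K$ tends to zero. The nearest points of $\mathcal K$ would then converge to $w$ weakly but not in $L^2$.

Fix $\theta>0$. Put $G=E(Y^*Y)$ and $Q=1_{(0,\theta)}(G)$. Eventually the column $d=E(Y^*\eta_\iota)$ satisfies $\|d\|_2\le\theta^3$. Faithfulness of $E$ gives $Y1_{\{0\}}(G)=0$, and so $1_{\{0\}}(G)d=0$. Hence the column $c=G^{-1}1_{[\theta,\infty)}(G)d$ satisfies
$$Gc=d-Qd,\qquad \|c\|_2\le\theta^2.$$

Let $r\in N$ be the complement in $e$ of the join of $1_{(\theta,\infty)}(|c|)$ and the right support of $Qd$. Then
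$$Gcr=dr,\qquad\|cr\|\le\theta,\qquad \tau(e-r)\le\theta^2+(\operatorname{Tr}\otimes\tau)(Q).$$
Therefore $(1+\theta\|Y\|)^{-1}(w+\eta_\iota-Yc)r$ belongs to $\mathcal K$. Its $L^2$-distance from $w+\eta_\iota$ is at most
$$2\theta\|Y\|+\big(\theta^2+(\operatorname{Tr}\otimes\tau)(Q)\big)^{1/2}.$$
This bound tends to zero with $\theta$. ∎

## 3. The lifting theorem

As in [BR], we solve the problem on a fixed proportion of the space and iterate. As in [Ra], we use rotations with coefficients in an abelian algebra. The difficulty in several variables is that a compression of a commuting tuple need not commute. We therefore keep track only of means, and recover commuting pieces with Lemma 2.2.

We may assume that $N$ is diffuse. Otherwise, enlarge each matrix summand $N_i$, with unit $z_i$, by adjoining a masa of the II₁ factor $N_i'\cap z_iMz_i$. The resulting algebra $\tilde N$ is diffuse. It still has uniform infinite index, because no corner of $M$ embeds in a finite type I algebra. Since $E_N=E_NE_{\tilde N}$, a solution for $\tilde N$ is a solution for $N$.

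In this section, $A\subset N$ is a diffuse abelian von Neumann algebra containing $a$. We write $E=E_N$ and fix an arbitrary tuple $x$ in $M$.

A *block* is a pair $(e,f)$ of nonzero projections $e\in A$, $f\in M$ with $\tau(e)=\tau(f)$ and $\tau(ae)=\tau(xf)$. Sums of blocks are always orthogonal in both coordinates. For a simplex $\Delta$ with centroid $c$, put $\Delta_r=c+r(\Delta-c)$.

A block is *centred* if there are a $d$-dimensional simplex $\Delta\subset\mathbb R^n$, with $0\le d\le n$ and vertices $\lambda_0,\dots,\lambda_d$, and projections $f_j$ such that
$$f=\sum_{j=0}^d f_j,\qquad\tau(f_j)=\frac{\tau(f)}{d+1},\qquad m(f_j)=\lambda_j,\qquad e\le1_{\Delta_{1/4}}(a).$$
In that case $\tau(ae)=\tau(e)c$.

**Lemma 3.1 (subdivision).** *Let $e\in A$ and $f\in M$ be nonzero projections. Let $D\subset fMf$ be an abelian von Neumann algebra with unit $f$, and put $b=E_D(fxf)$. Define $\mu'(S)=\tau(e1_S(a))$ and $\nu'(U)=\tau(f1_U(b))$. If there is a strictly tame martingale kernel $\gamma$ from $\mu'$ to $\nu'$, then $(e,f)$ is a countable sum of centred blocks.*

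*Proof.* Fix $R>\operatorname{diam}\operatorname{supp}\nu'$. For each flat $L$, choose a simplex $\Sigma_L$ of dimension $\dim L$, with centroid $0$, in the unit ball of the vector space $L-L$.

If $L$ is the flat at $p$, then $p\in L$ and the covariance of $\gamma_p$ is positive definite on $L-L$. We can therefore partition a conull set into countably many Borel sets $X_i$ of positive measure with these properties:

* the flat is a fixed $L_i$ on $X_i$;
* the covariances on $X_i$ are at least $\kappa_i>0$ on $L_i-L_i$;
* $X_i-X_i\subset\frac14r_i\Sigma_{L_i}$, where $r_i=\kappa_i/R$.

Write $\int_{X_i}\gamma_p\,d\mu'(p)=k_i\nu'$, so that $\sum k_i=1$ a.e. The probability measure $k_i\nu'/\mu'(X_i)$ is carried by $L_i$. Its barycentre $c_i$ is that of $\mu'|_{X_i}$, and its covariance $C_i$ is at least $\kappa_i$ on $L_i-L_i$.

Let $\beta_{i0},\dots,\beta_{id_i}$ be the vertices of $\Sigma_{L_i}$, and put
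$$h_{ij}(y)=\frac{k_i(y)}{d_i+1}\Big(1+r_i\langle C_i^{-1}\beta_{ij},\,y-c_i\rangle\Big).$$
When $d_i=0$, the inner product is read as $0$. These functions are nonnegative $\nu'$-a.e. and sum to $1$. The measure $h_{ij}\nu'$ has mass $\mu'(X_i)/(d_i+1)$ and barycentre $c_i+r_i\beta_{ij}$.

Apply Lemma 2.1 to the elements $h_{ij}(b)\in D$, in a masa of $fMf$ containing $D$. Since $\tau(xh_{ij}(b))=\tau(bh_{ij}(b))$, we obtain projections $f_{ij}$ with sum $f$ and
$$\tau(f_{ij})=\frac{\mu'(X_i)}{d_i+1},\qquad m(f_{ij})=c_i+r_i\beta_{ij}.$$
By convexity, $X_i\subset c_i+\frac14r_i\Sigma_{L_i}$. Hence each pair $\big(e1_{X_i}(a),\sum_jf_{ij}\big)$ is a centred block. ∎

**Lemma 3.2 (one step).** *Let $(e,f)$ be a centred block, and let $F\subset M$ be finite. There is a partial isometry $v\in fMe$, with $e'=v^*v\in A$, such that*
$$\tau(e')\ge\frac{\tau(e)}{4n+4},\qquad E(v^*xv)=ae',\qquad E(y^*v)=0\quad(y\in F),$$
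*and $(e-e',f-vv^*)$ is a countable sum of centred blocks.*

*Proof.* By Lemma 2.1, split $f_j=f_j'+f_j''$ into projections of equal trace, both of mean $\lambda_j$. We keep the $f_j''$ in reserve.

*Scalar pieces.* Take a maximal family of systems $(g_{k0},\dots,g_{kd})$ of projections, all mutually orthogonal, such that
$$g_{kj}\le f_j',\qquad \tau(g_{kj})=t_k>0,\qquad g_{ki}xg_{kj}=\delta_{ij}\lambda_jg_{kj}.$$
The remainders $f_j'-\sum_kg_{kj}$ have equal traces. If they were nonzero, they would have means $\lambda_j$, and Lemma 2.2(b) followed by Lemma 2.2(a) would enlarge the family. Thus $\sum t_k=\tau(f)/(2d+2)$. Keep finitely many indices $k$ carrying at least half of this sum.

*The rotation.* By Lemma 2.1, choose orthogonal projections $e_k\in Ae$ with $\tau(e_k)=t_k$ and $\tau(ae_k)=t_kc$. Barycentric coordinates in $\Delta$ give $\alpha_j\in(Ae)_+$ with $\sum\alpha_j=e$ and $\sum\lambda_j\alpha_j=ae$.

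For each $k$ in turn, choose partial isometries $w_{kj}$ from $e_k$ onto $g_{kj}$, and set
$$v_k=\sum_jw_{kj}\alpha_j^{1/2}.$$
By Lemma 2.3, we can arrange that $E(y^*w_{kj})=0$ for $y\in F$, and that $E(v_l^*xw_{kj})=0$ for $l<k$. Then
$$v_k^*v_k=e_k,\qquad v_k^*xv_k=ae_k,\qquad E(v_l^*xv_k)=0\quad(l\ne k).$$
The $v_k$ have orthogonal ranges. So $v=\sum v_k$ is a partial isometry satisfying the three displayed assertions of the lemma.

*The remainder.* The projection $g=\sum_jf_j'-vv^*$ satisfies $\tau(xg)=\tau(g)c$ and $\tau(g)<\tau(f)/2$. By Lemma 2.1, split it into $d+1$ projections $g_j$ of equal trace with $\tau(xg_j)=\tau(g_j)c$. The projections $\tilde f_j=f_j''+g_j$ have equal traces and sum to $f-vv^*$. Their means are the vertices of $\Delta_r$, where
$$r=\frac{\tau(f)/2}{\tau(f)/2+\tau(g)}>\frac12.$$

Barycentric coordinates in $\Delta_r$ are strictly positive on $\Delta_{1/4}$. They therefore define a martingale kernel with a single flat. The measure $S\mapsto\tau((e-e')1_S(a))$ has barycentre $c$, so this kernel sends it to the uniform measure of the same mass on the vertices of $\Delta_r$. Now apply Lemma 3.1 with $D=\operatorname{span}\{\tilde f_j\}$. ∎

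**Proposition 3.3.** *If $(e,f)$ is a countable sum of centred blocks, there is $V\in M$ with $V^*V=e$, $VV^*=f$ and $E(V^*xV)=ae$.*

*Proof.* Start with $V=0$. We maintain a partial isometry $V\in fMe$ with $V^*V\in A$ and $E(V^*xV)=aV^*V$, whose remainder $(e-V^*V,f-VV^*)$ is a countable sum of centred blocks.

Choose finitely many of these blocks carrying at least half of the remaining trace. Apply Lemma 3.2 to each in turn, with $F=\{x_1V,\dots,x_nV\}$ for the current $V$, and replace $V$ by $V+v$. The choice of $F$ makes the cross terms vanish under $E$, so the stated properties persist.

One such round multiplies the remaining trace by at most $1-1/(8n+8)$. Repeating it gives partial isometries that extend one another. They converge $*$-strongly to the required $V$. ∎

**Proof of Theorem A.** In the strictly tame case, take $x=s$, $e=f=1$ and $D=W^*(s)$. Lemma 3.1 and Proposition 3.3 give a unitary $V$ with $E(V^*sV)=a$.

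In the tame case, let $X_0=\{p:\gamma_p=\delta_p\}$ and $e=1-1_{X_0}(a)$. If $e=0$, then $a\in\mathcal O(s)$. Otherwise, choose a commuting tuple $x$ in $eMe$ whose law for $\tau|_{eMe}$ is $\nu-\mu|_{X_0}$. The restriction of $\gamma$ to the complement of $X_0$ is strictly tame. Hence $E(V^*xV)=ae$ for a unitary $V$ of $eMe$. The commuting tuple $t=a(1-e)+V^*xV$ has law $\nu$, and $E(t)=a$. ∎

**Proof of Corollary 1.1.** (2) If $\mu$ is purely atomic, every kernel is strictly tame. The same holds if $\nu$ is purely atomic, since almost every flat is then spanned by finitely many atoms.

(3) There is at most one flat of positive dimension.

(4) Given a martingale kernel $\gamma$, assign the measure $(1-\varepsilon)\gamma_p+\varepsilon\nu$ to the point $(1-\varepsilon)p+\varepsilon\tau(s)$. This kernel has one flat.

(1) Let $\gamma_p$ be the product measure on $\{0,1\}^n$ with barycentre $p$. Apply Theorem A to a commuting tuple with law $\int\gamma_p\,d\mu(p)$. When $\sum a_k=1$, use instead the measure with mass $p_k$ at the $k$-th basis vector. ∎

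## 4. Normal operators

We now work in the setting of Theorem B, so $A$ is a masa of $M$. The key point is that every solution $t$ must commute with $Z$. This rests on a planar fact, a simple relative of R. L. Moore's theorem that a family of disjoint triods in the plane is countable. We write $\operatorname{ri}$ for relative interior.

**Lemma 4.1.** *For all but countably many cells $I$ that are nondegenerate segments, $\operatorname{ri}I$ meets no other cell.*

*Proof.* Suppose $y\in\operatorname{ri}I\cap K'$ for a cell $K'\ne I$, and choose $y'\in\operatorname{ri}K'$. By (P2), $y'\neq y$, and the segment $(y,y']\subset\operatorname{ri}K'$ misses $\operatorname{ri}I$. So $y'$ is not on the line of $I$.

Suppose there are uncountably many such $I$, and choose one triple $(I,y,y')$ for each. By separability, some triple $(I,y,y')$ is a limit of others $(J,w,w')$. Choose affine coordinates in which $I$ is horizontal, $y=(0,0)$ and $y'=(0,1)$. Fix $c>0$ with $[-c,c]\times\{0\}\subset\operatorname{ri}I$.

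For a sufficiently close triple, $\operatorname{ri}J$ contains the graph over $[-c,c]$ of an affine function $\psi$ with $|\psi|<1/2$. Also, $w$ and $w'$ have first coordinates in $(-c,c)$, and $w'$ lies above $I$. By (P2), $\psi$ does not vanish on $[-c,c]$.

If $\psi>0$, then $(y,y']$ meets $\operatorname{ri}J$. This forces $K'=J$, which is impossible because $y$ lies strictly below $J$. If $\psi<0$, then $(w,w']$ meets $\operatorname{ri}I$ while $w\notin I$, which is impossible for the same reason. ∎

Each thin cell corresponds to a null set of points. After removing a null set from $X$, we may therefore assume that
$$p\in X_*,\quad q\in X,\quad K(q)\ne K(p)\quad\Longrightarrow\quad\operatorname{ri}K(p)\cap K(q)=\emptyset.\tag{3}$$
In particular, two such cells share at most one point. By Lusin's theorem, we may also assume that $X_*$ is a countable union of compact sets on each of which $K$ is continuous.

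**Lemma 4.2.** *If $t\in\mathcal O(s)$ and $E_A(t)=a$, then $t$ commutes with $Z$.*

*Proof.* By (1) and (P1), we have $1_S(a)1_U(t)=0$ whenever $K(p)\cap U=\emptyset$ for all $p\in S$. Let $\Pi$ be the joint spectral measure, on $\mathbb C^2$, of left and right multiplication by $t$ on $L^2(M)$. Thus $\Pi(U\times V)\xi=1_U(t)\,\xi\,1_V(t)$.

Let $C\subset X$ be compact with $K|_C$ continuous. The set $R_C=\bigcup_{p\in C}K(p)\times K(p)$ is compact. If an open rectangle $U\times V$ misses $R_C$, then each $K(p)$ with $p\in C$ misses $U$ or misses $V$. Splitting $C$ accordingly gives $1_U(t)1_C(a)1_V(t)=0$. Countably many such rectangles cover the complement of $R_C$, so
$$\Pi(R_C)1_C(a)=1_C(a).$$

Now let $S=X_*\cap K^{-1}(\mathcal S)$ and $e=1_S(a)$. Up to null sets, both $S$ and $X\setminus S$ are countable disjoint unions of such compact subsets $C$. Let $R$ and $R'$ be the corresponding unions of the sets $R_C$. Then $\Pi(R)e=e$ and $\Pi(R')(1-e)=1-e$. By (3), $R\cap R'$ lies in the diagonal of $\mathbb C^2$.

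The vector $\xi=[t,e]=-[t,1-e]$ is fixed by both $\Pi(R)$ and $\Pi(R')$. Hence
$$\xi=\Pi(R\cap R')\xi=\int_{R\cap R'}(y-y')\,d\Pi(y,y')\,e=0.\qquad∎$$

**Lemma 4.3.** *The measure $\int_{X_*}\gamma_p\,d\mu(p)$ is the same for all martingale kernels $\gamma$ from $\mu$ to $\nu$.*

*Proof.* Let $\eta$ be the image of $1_{X_*}(p)\,\gamma_p(dy)\,\mu(dp)$ under $(p,y)\mapsto(K(p),y)$. We show that $\eta$ does not depend on $\gamma$.

The set $G=\{(I,y):I\in K(X_*),\ y\in\operatorname{ri}I\}$ is $\sigma$-compact. By (P2), the second projection is injective on $G$, so it is a Borel isomorphism onto a Borel set $O\subset\mathbb C$. By (P1) and (3), it carries $\eta|_G$ to $\nu|_O$. Thus $\eta|_G$ does not depend on $\gamma$.

Disintegrate $\eta$ over its first marginal $K_*(\mu|_{X_*})$ into probability measures $\eta_I$ on the segments $I$. For almost every $I$, the restriction of $\eta_I$ to $\operatorname{ri}I$ is now determined. So is its barycentre, which is the conditional mean of $p$ given $K(p)=I$. Total mass and barycentre then determine the masses at the two endpoints. ∎

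**Proof of Theorem B.** Put $P=Z'\cap M$. Then $A$ is a masa of $P$. So $A=\int^\oplus A_\omega\,d\omega$, where almost every $A_\omega$ is a masa of $P_\omega$, and $E_A|_P$ is the direct integral of the $E_{A_\omega}$.

*Necessity.* Let $t\in\mathcal O(s)$ satisfy $E_A(t)=a$. By Lemma 4.2, $t\in P$. The laws $\nu_\omega$ of the operators $t_\omega$ satisfy (1) and (2).

*Sufficiency.* Let $(\nu_\omega)$ be given. A *martingale coupling* is a measure $\gamma_p(dy)\,\mu(dp)$ arising from a martingale kernel. By Strassen's theorem and the Jankov–von Neumann selection theorem, we can choose martingale couplings $\Gamma_\omega$ of $\mu_\omega$ and $\nu_\omega$ measurably in $\omega$. Then $\Gamma=\int\Gamma_\omega\,d\omega$ is a martingale coupling of $\mu$ and $\nu$. We solve the problem in each fibre.

First consider the fibres under $z$. Since $Z$ is central in $P$, for almost every such $\omega$ the map $K$ is $\mu_\omega$-a.e. equal to a single segment $I_\omega$. Applying (P1) to $\Gamma$ shows that $\nu_\omega$ is carried by $I_\omega$. Parametrizing its line turns the fibre problem into a self-adjoint one. If $P_\omega$ is a II₁ factor, Corollary 1.1(3) solves it. If $P_\omega\cong M_d(\mathbb C)$, condition (2) and the classical Schur–Horn theorem [Ho] solve it.

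If $z\neq1$, there is one further fibre, $P_{\omega_0}=(1-z)M(1-z)$. Lemma 4.3, applied to $\Gamma$ and $\hat\gamma$, gives
$$\tau(1-z)\,\nu_{\omega_0}=\int_{X\setminus X_*}\hat\gamma_p\,d\mu(p).$$
So $\hat\gamma$ is a martingale kernel from $\mu_{\omega_0}$ to $\nu_{\omega_0}$. On $X\setminus X_*$, its only possible flats of positive dimension are the plane and the lines of the countably many segments $I$ with $\mu\{K=I\}>0$. It is therefore tame, and Theorem A applies.

Thus almost every $P_\omega$ contains a normal operator $t_\omega$ with $\|t_\omega\|\le\|s\|$, law $\nu_\omega$, and $E_{A_\omega}(t_\omega)=a_\omega$. These are Borel conditions on $(\omega,t_\omega)$: the law is specified by $*$-moments, and the expectation by traces against a countable dense family of sections of $(A_\omega)$. A second application of the selection theorem gives $t=\int^\oplus t_\omega\,d\omega$. This operator is normal, has law $\nu$, and satisfies $E_A(t)=a$. ∎

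**Proof of Corollary 1.2.** Part (1) is immediate.

(2) Suppose $z\ne0$ and $t$ is a solution. The algebra $Zz\oplus A(1-z)$ is diffuse. Every diffuse subalgebra of a generator masa $A$ has relative commutant $A$, by [Po1]. Lemma 4.2 therefore gives $tz\in A$, so $tz=az$. Hence the kernel (1) carries $\mu|_{X_*}$ to itself. By Lemma 4.3, so does $\hat\gamma$. This is impossible, because $\hat\gamma_p$ has positive variance on $X_*$ and so strictly increases the second moment.

(3) The proof of Theorem B shows that condition (1) of that theorem forces $\nu_\omega$, for a.e. $\omega$ under $z$, to be carried by $I_\omega\cap\mathbb T=\{\zeta_0,\zeta_1\}$. Its barycentre then forces $\nu_\omega\{\zeta_1\}=\tau_\omega(b(a_\omega))$. So condition (2) of the theorem is exactly the stated integrality condition. ∎

## 5. When majorization suffices

**Proof of Theorem C.** Sufficiency follows from Corollary 1.1(2) and (3). Suppose that $\nu$ is neither purely atomic nor carried by a line.

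Let $Y$ be a random vector with law $\nu$. We will choose a random variable $W$ on the same probability space, enlarged if necessary, whose law $\rho$ is not purely atomic. Let $B$ be the complement of the set of atoms of $\rho$.

Since $A$ is diffuse with separable predual, there is a trace-preserving embedding $\iota:L^\infty(\rho)\to A$ that maps the nonatomic summand **onto** $Ae$, where $e=\iota(1_B)$. Put
$$\beta(W)=\mathbb E[Y\mid W],\qquad a=\iota(\beta).$$
Jensen's inequality gives $a\prec s$. We will show that, for suitable $W$, no $t\in\mathcal O(s)$ satisfies $E_A(t)=a$.

It is enough to do this for $n=2$. Almost every linear map $\Lambda:\mathbb R^n\to\mathbb R^2$ keeps three given noncollinear points of $\operatorname{supp}\nu$ noncollinear. By Fubini's theorem, almost every $\Lambda$ also sends the nonatomic part of $\nu$ to a nonatomic measure. Choose $W$ for $\Lambda Y$. A solution $t$ for $Y$ would then give a solution $\Lambda t$ for $\Lambda Y$.

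So let $\nu$ be a measure on $\mathbb C$, with nonatomic part $\nu_c\ne0$, and suppose that $t$ is a solution. In both cases below we show that $t$ commutes with the range of $\iota$. Since $Ae$ is a masa of $eMe$, it follows that $te\in Ae$, and hence
$$te=ae.\tag{4}$$

*Case 1: $\nu_c$ is carried by a line.* Then $\nu$ has an atom off that line, which we translate to $0$. Put $W=Y/|Y|$ when $Y\ne0$. On the event $Y=0$, give $W$ the same conditional law that it has on the event $Y\neq0$. Radial projection is injective on the line, so $\rho$ is not purely atomic.

For the unitary $w=\iota(\mathrm{id})$, we have
$$\tau(w^*t)=\tau(w^*a)=\mathbb E|Y|=\|w^*t\|_1.$$
Hence $w^*t\ge0$, that is, $t=w|t|$. Normality gives $w|t|^2w^*=|t|^2$. So $t$ commutes with $w$, and (4) holds.

Now $\overline W\beta(W)=\mathbb E[\,|Y|\mid W]>0$ almost surely, because $W$ is independent of the event $Y\ne0$. So $ae$ has support $e$. On the other hand, since $t=w|t|$, the support of $te$ has trace
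$$\nu\{y\ne0:y/|y|\in B\}=(1-\nu\{0\})\,\tau(e)<\tau(e).$$
This contradicts (4).

*Case 2: $\nu_c$ is not carried by a line.* We choose two normalized restrictions $\sigma_0,\sigma_1$ of $\nu_c$ with disjoint compact supports. If two distinct lines $\ell_0,\ell_1$ have positive $\nu_c$-measure, take $\sigma_j$ on a compact segment of $\ell_j\setminus\ell_{1-j}$. Otherwise, a nonzero restriction of $\nu_c$ vanishes on every line, and we restrict it further to two disjoint closed discs.

Define Borel sets $C_\alpha$, indexed by binary words, starting with $C_\emptyset=\mathbb C$. By the ham sandwich theorem, there is a line $\{\phi_\alpha=0\}$, with $\phi_\alpha$ real affine, whose open sides each carry at most half of $\sigma_j|_{C_\alpha}$, for $j=0,1$. This line is null for both measures. Indeed, in the first alternative it cannot be $\ell_j$, since $\sigma_{1-j}$ lies strictly on one side of $\ell_j$. Put
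$$C_{\alpha0}=C_\alpha\cap\{\phi_\alpha>0\},\qquad C_{\alpha1}=C_\alpha\setminus C_{\alpha0}.$$

Let $h:\mathbb C\to\{0,1\}^{\mathbb N}$ record the sets containing a given point. Then $h_*\sigma_0$ and $h_*\sigma_1$ both equal the fair coin-tossing measure. Take $W=h(Y)$. Its law dominates a positive multiple of that measure, so it is not purely atomic.

Let $e_\alpha$ be the image under $\iota$ of the indicator of the cylinder $\alpha$. We claim that $e_\alpha=1_{C_\alpha}(t)$. Assume this for $\alpha$, and put $b=e_\alpha\phi_\alpha(t)$. Then
$$\tau(e_{\alpha0}b)=\tau(e_{\alpha0}\phi_\alpha(a))=\int_{C_{\alpha0}}\phi_\alpha\,d\nu=\tau(b_+).$$
It follows that $e_{\alpha0}$ dominates the support $1_{C_{\alpha0}}(t)$ of $b_+$. These two projections have equal traces, so they coincide. Subtracting from $e_\alpha$ gives the claim for $\alpha1$.

Thus $\iota(g)=(g\circ h)(t)$ for every bounded Borel $g$, and (4) holds. It says that $y=\beta(h(y))$ for $\nu$-a.e. $y\in h^{-1}(B)$. Since $B$ has countable complement, this identity holds $\sigma_j$-a.e. for $j=0,1$. So, almost everywhere for coin-tossing measure, $\beta$ takes values in both $\operatorname{supp}\sigma_0$ and $\operatorname{supp}\sigma_1$. These supports are disjoint, a contradiction. ∎

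## 6. Three or more variables

For $n\ge3$, a description of all solvable pairs $(a,s)$ would include a description of the diagonals of normal matrices. No satisfactory one is known beyond size $3$; see [KS].

To see the inclusion, let $h$ be a self-adjoint generator of a masa $A_0$ in the hyperfinite II₁ factor $\mathcal R$. Put $M=M_k(\mathbb C)\otimes\mathcal R$ and $A=D_k\otimes A_0$, where $D_k$ is the diagonal algebra. For a normal matrix $T$ and a diagonal matrix $T_0$, consider
$$s=(1\otimes h,\ T\otimes1),\qquad a=(1\otimes h,\ T_0\otimes1),$$
regarded as self-adjoint triples.

Suppose $t=(t_1,t_2)\in\mathcal O(s)$ and $E_A(t)=a$. Since $\|E_A(t_1)\|_2=\|t_1\|_2$, we have $t_1=1\otimes h$. Hence $t_2\in M_k(\mathbb C)\otimes A_0$. Almost every fibre of $t_2$ is a normal matrix with the eigenvalues of $T$ and with diagonal $T_0$. So $a\in E_A(\mathcal O(s))$ if and only if $T_0$ is the diagonal of a unitary conjugate of $T$.

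In two variables, Lemma 4.2 and (P1) reduce the matrix problems that can occur to self-adjoint ones. This is why a complete answer is possible for normal operators.
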